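# Convergence of the largest eigenvalue of normalized sums of randomly anticommuting matrices and of random Pauli strings

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $P_1,\dots,P_m$ be Hermitian unitary matrices with $P_iP_j=\epsilon_{ij}P_jP_i$, where the $\epsilon_{ij}$ are independent random signs with mean $q\in(-1,1)$. We show that the largest eigenvalue of $m^{-1/2}\sum_iP_i$ tends to $2/\sqrt{1-q}$ almost surely. More generally, Speicher's central limit theorem holds in operator norm for every polynomial in several such sums. We also show that the largest eigenvalue of a normalized sum of $m$ random Pauli strings on $n$ qubits tends to $2$ in probability as $m,n\to\infty$, with no relation imposed between $m$ and $n$.

**Keywords:** hypercontractivity; maximum eigenvalue; Pauli strings; $q$-Gaussian variables; strong convergence

## 1. Introduction

Fix $-1<q<1$ and an integer $d\ge1$. Let $\epsilon_{ij}=\epsilon_{ji}$, for distinct $i,j\in\{1,\dots,d\}\times\mathbb N$, be independent signs with mean $q$. Put $J_a=\{a\}\times\{1,\dots,m\}$ and $J=\bigcup_aJ_a$. Consider the algebra $\mathcal A$ generated by $P_i$, $i\in J$, subject to
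$$P_i^*=P_i,\qquad P_i^2=I,\qquad P_iP_j=\epsilon_{ij}P_jP_i\quad(i\ne j).\tag{1.1}$$
The ordered products $P_x=\prod_{i\in x}P_i$, $x\subset J$, form a basis, which we declare orthonormal. Left multiplication then represents $\mathcal A$ by matrices of order $2^{dm}$. Their normalized trace $\tau$ vanishes on $P_x$ for $x\neq\emptyset$. Define
$$S_a=\frac1{\sqrt m}\sum_{i\in J_a}P_i,\qquad a=1,\dots,d.$$
Speicher [15] proved that with probability one (see also [3])
$$\tau(S_{a_1}\cdots S_{a_k})\to\sum_\pi q^{\mathrm{cr}(\pi)}.\tag{1.2}$$
Here $\pi$ runs over the pairings of $\{1,\dots,k\}$ that join only positions with equal labels, and $\mathrm{cr}(\pi)$ is the number of crossings. The limit equals $\tau_q(G_{a_1}\cdots G_{a_k})$, where $G_1,\dots,G_d$ are the bounded operators known as $q$-Gaussians and $\tau_q$ is a faithful trace (see [4] and [5]). The spectrum of $G_a$ is $[-2/\sqrt{1-q},\,2/\sqrt{1-q}]$. For $q=0$ its distribution is the semicircle law.

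Much less is known about the extreme eigenvalues. For Gaussian random matrices, Haagerup and Thorbjørnsen [9] showed that the norms of all polynomials converge. Applications of Speicher's model, such as [3] and [13], have had only convergence of moments available. To our knowledge, it was not even known whether $\|S_1\|$ stays bounded. The Lovász number estimate of Hastings and O'Donnell [10] gives $O(m^{1/4})$.

The difficulty is that the order of the matrices is exponential in $m$, so moments of order $k\gg m$ are needed. Their expectations are too large. A given set of $t\sqrt m$ generators commutes with probability $e^{-O(t^2m)}$, and then $\|S_1\|\ge t$. Hence $(E\tau S_1^{2k})^{1/2k}\to\infty$ when $k/m\to\infty$.

We prove that the norms nevertheless converge. Write $S=(S_1,\dots,S_d)$ and $G=(G_1,\dots,G_d)$.

**Theorem 1.** *For every noncommutative polynomial $f$, as $m\to\infty$,*
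$$\|f(S)\|\to\|f(G)\|\qquad\text{a.s.}$$
*In particular, $\lambda_{\max}(S_1)\to2/\sqrt{1-q}$ a.s.*

The upper bound comes from a tail estimate.

**Theorem 2.** *Let $f$ be a self-adjoint noncommutative polynomial and $\eta>0$. For all large $m$,*
$$P\big(\lambda_{\max}(f(S))\ge\lambda_{\max}(f(G))+\eta\big)\le\exp(-m^{1/5}).$$

A closely related ensemble arises in quantum computation. Let $W_1,\dots,W_m$ be independent and uniform on the $4^n$ tensor products of $n$ Pauli matrices, identity factors allowed. Let $\xi_1,\dots,\xi_m$ be independent uniform signs, and set
$$H=\frac1{\sqrt m}\sum_{i=1}^m\xi_iW_i .$$
Chen, Dalzell, Berta, Brandão and Tropp [8] showed that the spectrum of $H$ has the semicircle edges $\pm2$ when $m$ exceeds a fixed power of $n$. The universality theorem of Brailovskaya and van Handel [6] gives this for $m/n^4\to\infty$, and Tropp's comparison theorem [16] gives it for $m/n^2\to\infty$. This leaves the question of how many terms are really needed. We show that any growing number suffices.

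**Theorem 3.** *Suppose that $m\to\infty$ and $n\to\infty$, in any manner. Then*
$$\lambda_{\max}(H)\to2,\qquad\lambda_{\min}(H)\to-2\qquad\text{in probability.}$$

The algorithm of [8] prepares a state of nearly minimal energy by measuring the energy of the maximally mixed state. It relies on a fixed proportion of the spectrum lying near the minimum. Theorem 3 extends this property to the whole range of parameters.

**Theorem 4.** *Under the assumptions of Theorem 3, for each $0<\eta<1$,*
$$2^{-n}\,\#\{j:\lambda_j(H)\le(1-\eta)\lambda_{\min}(H)\}\to\frac1{2\pi}\int_{2-2\eta}^2\sqrt{4-x^2}\,dx\qquad\text{in probability.}$$

**Remark 1.** Our plan loosely resembles that of Chen and Pan [7], who located the edge of a normalized sample covariance matrix for an arbitrary rate $p/n\to0$. They truncate, separate the diagonal from the rest, and use a trace of order much larger than the logarithm of the dimension. Here the separation is made for each summand, in the eigenbasis of the remaining ones. The nearly diagonal part is negligible on rare eigenvectors. The off-diagonal part is removed by a Schrieffer–Wolff rotation [14], built with a smooth filter as in [11]. Path counting is replaced by Biane's hypercontractive inequality [3], iterated in the manner of Herbst's argument (see [12]).

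**Remark 2.** Every family of matrices satisfying (1.1) is a representation of $\mathcal A$, so Theorem 2 applies to it as well. Theorem 1 also shows that the $C^*$-algebra generated by $G_1,\dots,G_d$ is MF for every $-1<q<1$. We do not address the fluctuations of the largest eigenvalue.

## 2. Proof of Theorem 1

From now on, $C$ and $c$ are positive constants depending only on $q$, $d$ and $f$, not necessarily the same at each occurrence. For a matrix $Y$ with normalized trace $\tau$, we write $\|Y\|_r=(\tau|Y|^r)^{1/r}$.

For each fixed $k$, (1.2) gives
$$\liminf_{m\to\infty}\|f(S)\|\ge\lim_{m\to\infty}\|f(S)\|_{2k}=\big(\tau_q|f(G)|^{2k}\big)^{1/2k}\qquad\text{a.s.}$$
Since $\tau_q$ is faithful, the right side tends to $\|f(G)\|$ as $k\to\infty$.

For the opposite inequality, apply Theorem 2, proved in the next section, to $f^*f$. The Borel–Cantelli lemma yields $\limsup\|f(S)\|\le\|f(G)\|$ a.s.

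Finally, let $\sigma_i$ be the trace-preserving automorphism of $\mathcal A$ that sends $P_i$ to $-P_i$ and fixes the other generators. Applying all the $\sigma_i$ shows that the spectrum of $S_a$ is symmetric. Thus $\lambda_{\max}(S_a)=\|S_a\|$, which gives the last assertion.

## 3. Proof of Theorem 2

Fix a smooth, compactly supported real function $h$ with $h(x)=x$ for $|x|\le1+2/\sqrt{1-q}$. We treat two cases together.

- Case I: $X=S_1$ and $\lambda=2/\sqrt{1-q}$.
- Case II: $X=f(h(S_1),\dots,h(S_d))$ and $\lambda=\lambda_{\max}(f(G))$.

The result in Case I will show that the truncation in Case II changes nothing. Put
$$\phi(\beta)=\beta^{-1}\log\tau e^{\beta X},\qquad\kappa=1+\max\{|q|,1/2\}.$$
The function $\phi$ is nondecreasing, $\|e^{\beta X}\|_r=e^{\beta\phi(r\beta)}$, and
$$\phi(\beta)\le\lambda_{\max}(X)\le\phi(\beta)+dm\log2/\beta .\tag{3.1}$$
We shall prove that $\phi(2\beta)-\phi(\kappa\beta)\le C\beta^{-1/10}$ with high probability, up to $\beta=m^{5/4}$.

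We first isolate the dependence on one generator. For $i\in J$, let $\mathcal A_i$ be the subalgebra generated by the $P_j$ with $j\ne i$. Let $X_i(t)$ be obtained from $X$ by replacing the summand $m^{-1/2}P_i$ with $tP_i$.

The first three derivatives of $X_i(t)$ have norm at most $C$. This is clear in Case I. In Case II it follows from Fourier inversion for $h$ and Duhamel's formula. The same formulas give
$$X_i'(0)=\int Y_uP_iY_u'\,d\nu(u).\tag{3.2}$$
Here $\nu$ has mass at most $C$, and $Y_u,Y'_u\in\mathcal A_i$ are contractions that do not depend on the signs $(\epsilon_{ij})_{j}$.

Set $A_i=X_i(0)\in\mathcal A_i$ and $B_i=m^{-1/2}X_i'(0)$. Separating even and odd parts in Taylor's formula, we obtain Hermitian matrices $D_i,R_i$ with
$$X=A_i+D_i+(B_i+R_i),\qquad\sigma_iX=A_i+D_i-(B_i+R_i),\tag{3.3}$$
$$\|B_i\|\le\gamma,\qquad\|D_i\|\le\gamma^2,\qquad\|R_i\|\le\gamma^3,\qquad\gamma=Cm^{-1/2}.$$

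The next three lemmas are deterministic. For $\Psi\in\mathcal A$, write $\Psi=\sum_x\hat\Psi(x)P_x$.

**Lemma 1** (Biane [3]). *For any choice of the signs and any $\Psi\in\mathcal A$,*
$$\sum_x(\kappa-1)^{|x|}|\hat\Psi(x)|^2\le\|\Psi\|_\kappa^2 .$$

*Proof.* We recall the short argument. The Ball–Carlen–Lieb inequality [2] states that, for $1\le\kappa\le2$,
$$\Big(\frac{\|U+V\|_\kappa^\kappa+\|U-V\|_\kappa^\kappa}{2}\Big)^{2/\kappa}\ge\|U\|_\kappa^2+(\kappa-1)\|V\|_\kappa^2 .$$
Write $\Psi=U+VP_i$ with $U,V\in\mathcal A_i$. Since $\sigma_i$ preserves the norms, $\|\Psi\|_\kappa^2\ge\|U\|_\kappa^2+(\kappa-1)\|V\|_\kappa^2$. Induction on the number of generators finishes the proof. $\square$

The following lemma contains the separation into nearly diagonal and off-diagonal parts. Its point is that the second-order effects of $B$ and $-B$ coincide.

**Lemma 2.** *Let $A,B,D,R$ be Hermitian matrices with $\|B\|\le\gamma$, $\|D\|\le\gamma^2$ and $\|R\|\le\gamma^3$. Put $X_\pm=A+D\pm(B+R)$ and $Z=\max_\pm\|e^{\beta X_\pm}\|_2$. If $\gamma\le\delta\le1$ and $\beta\delta\ge1$, then, with an absolute constant $C$,*
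$$\|e^{\beta X_+}-e^{\beta X_-}\|_2\le C\Big(\frac\gamma\delta+\frac{\beta\gamma^3}{\delta^2}\Big)Z+C\beta e^{4\beta\delta}\,\|e^{\beta A/2}Be^{\beta A/2}\|_2 .$$

*Proof.* Work in a basis in which $A=\mathrm{diag}(a_1,\dots,a_N)$. Fix a smooth even function $0\le\chi\le1$, supported in $[-1,1]$ and equal to $1$ near $0$. Define
$$(B_0)_{jl}=\chi\Big(\frac{a_j-a_l}\delta\Big)B_{jl},\qquad B_1=B-B_0,\qquad K_{jl}=\frac{(B_1)_{jl}}{a_j-a_l},$$
with $K_{jl}=0$ when $a_j=a_l$. Then $B_0^*=B_0$, $K^*=-K$ and $[K,A]=-B_1$.

The functions $\chi(x)$ and $(1-\chi(x))/x$ are square integrable together with their derivatives, so their Fourier transforms are integrable. Hence $B_0$ and $\delta K$ are integrals of $e^{\mathrm iuA}Be^{-\mathrm iuA}$ against measures of bounded total variation. Therefore
$$\|B_0\|+\|B_1\|\le C\gamma,\qquad\|K\|\le C\gamma/\delta .$$

Let $Y_\pm=e^{\pm K}X_\pm e^{\mp K}$. Taylor's formula for the unitary conjugation gives
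$$Y_\pm=A\pm B_0+F+R_\pm,\qquad F=D+[K,B-\tfrac12B_1],\tag{3.4}$$
where $\|F\|\le C\gamma^2/\delta$ and $\|R_\pm\|\le C\gamma^3/\delta^2$. The norm of $A$ does not enter these bounds, because $[K,A]=-B_1$. Moreover,
$$\|e^{\beta X_\pm}-e^{\beta Y_\pm}\|_2\le2\|K\|Z\le C\gamma Z/\delta .\tag{3.5}$$

If $Y_+u=yu$ and $Y_-v=y'v$, then
$$|\langle u,(e^{\beta Y_+}-e^{\beta Y_-})v\rangle|\le\beta\max\{e^{\beta y},e^{\beta y'}\}\,|\langle u,(Y_+-Y_-)v\rangle| .$$
By (3.4), $Y_+-Y_-=2B_0+R_+-R_-$. Summing over orthonormal eigenbases, we get
$$\|e^{\beta Y_+}-e^{\beta Y_-}\|_2\le2\beta\sum_\pm\|B_0e^{\beta Y_\pm}\|_2+C\beta\gamma^3\delta^{-2}Z .\tag{3.6}$$

It remains to bound $\|B_0e^{\beta Y}\|_2$ for $Y=Y_\pm$. Let $Q_t$ be the spectral projection of $A$ for $(-\infty,t)$. Let $u$ be a unit eigenvector of $Y$ with eigenvalue $y$. For $t\le y-\delta$, the identity $(y-A)u=(Y-A)u$ and (3.4) imply
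$$\|Q_tu\|\le\delta^{-1}\big(\|Q_tB_0u\|+C\gamma^2/\delta\big).$$
In particular, $\|Q_{y-\delta}u\|\le C\gamma/\delta$. The support of $\chi$ gives $Q_{y-2\delta}B_0=Q_{y-2\delta}B_0Q_{y-\delta}$. A second application therefore yields $\|Q_{y-2\delta}u\|\le C\gamma^2/\delta^2$.

Choose $t\in\delta\mathbb Z$ with $t+2\delta\le y<t+3\delta$. Then
$$\|B_0u\|\le\|B_0(I-Q_t)u\|+C\gamma^3/\delta^2 .$$
Square this, multiply by $e^{2\beta y}$ and sum over an orthonormal eigenbasis of $Y$, grouped according to $t$. The result is
$$\|B_0e^{\beta Y}\|_2^2\le C\gamma^6\delta^{-4}Z^2+2e^{6\beta\delta}\sum_{t\in\delta\mathbb Z}e^{2\beta t}\|B_0(I-Q_t)\|_2^2 .$$
Since $\beta\delta\ge1$, the last sum is at most
$$\frac2N\sum_{j,l}|(B_0)_{jl}|^2e^{2\beta a_l}\le\frac{2e^{\beta\delta}}N\sum_{j,l}|B_{jl}|^2e^{\beta(a_j+a_l)}=2e^{\beta\delta}\|e^{\beta A/2}Be^{\beta A/2}\|_2^2 .$$
Together with (3.5) and (3.6), this proves the lemma. $\square$

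For the rest of the paper, $\delta=\beta^{-1/10}$ and
$$\Theta(\beta)=\|e^{\beta X}\|_2^{-2}\sum_{i\in J}\|e^{\beta A_i/2}B_ie^{\beta A_i/2}\|_2^2 .$$

**Lemma 3.** *Let $m\geq C$ and $1\le\beta\le m^{5/4}$. For any choice of the signs, if $\Theta(\beta)\le e^{-9\beta\delta}$, then*
$$\phi(2\beta)-\phi(\kappa\beta)\le C\delta .$$

*Proof.* Let $\Psi=e^{\beta X}$ and define its average degree
$$L=\|\Psi\|_2^{-2}\sum_x|x|\,|\hat\Psi(x)|^2=\tfrac14\|\Psi\|_2^{-2}\sum_{i\in J}\|\Psi-\sigma_i\Psi\|_2^2 .$$
Lemma 1 and Jensen's inequality give $\|\Psi\|_\kappa^2\ge(\kappa-1)^L\|\Psi\|_2^2$. As $\kappa-1\ge1/2$, this implies
$$2\beta\,[\phi(2\beta)-\phi(\kappa\beta)]\le L .$$

We have $\gamma\le m^{-1/8}\le\delta$ and $\|\sigma_i\Psi\|_2=\|\Psi\|_2$. Applying Lemma 2 to (3.3) and summing over $i$, we find
$$L\le C\big(\delta^{-2}+\beta^2m^{-2}\delta^{-4}+\beta^2e^{8\beta\delta}\Theta(\beta)\big).$$
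The first term is $\beta^{1/5}$. The second is at most $\beta^{4/5}$, because $m^2\ge\beta^{8/5}$. The third is at most $\beta^2\exp(-\beta^{9/10})\le C$. Thus $L\le C\beta^{4/5}\le C\beta\delta$. $\square$

We now use the randomness of the signs. Let $E_i$ denote expectation over $(\epsilon_{ij})_j$, with the other signs fixed. For $i\notin x$ we have $P_iP_xP_i=\big(\prod_{j\in x}\epsilon_{ij}\big)P_x$. Hence, for Hermitian $U,V\in\mathcal A_i$ that do not depend on these signs,
$$E_i\,\tau(UP_iVP_i)=\sum_xq^{|x|}\,\overline{\hat U(x)}\,\hat V(x)\le\|U\|_\kappa\|V\|_\kappa ,$$
by the Cauchy–Schwarz inequality and Lemma 1.

Take $U=Y_u^*e^{\beta A_i}Y_u$ and $V=Y_u'e^{\beta A_i}Y_u'^*$. By (3.2) and Minkowski's inequality,
$$E_i\|e^{\beta A_i/2}B_ie^{\beta A_i/2}\|_2^2\le Cm^{-1}\|e^{\beta A_i}\|_\kappa^2 .$$
Markov's inequality shows that, with probability at least $1-Ce^{-\beta\delta}$,
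$$\sum_{i\in J}\|e^{\beta A_i}\|_\kappa^{-2}\,\|e^{\beta A_i/2}B_ie^{\beta A_i/2}\|_2^2\le e^{\beta\delta}.$$
Since $\|X-A_i\|\le\delta/2$ for large $m$, Weyl's inequality gives $\|e^{\beta A_i}\|_\kappa^2\le e^{\beta\delta}\|e^{\beta X}\|_\kappa^2$. On the same event, therefore,
$$\Theta(\beta)\le\exp\{2\beta\delta-2\beta[\phi(2\beta)-\phi(\kappa\beta)]\}.$$
Either $\phi(2\beta)-\phi(\kappa\beta)\le6\delta$, or Lemma 3 applies. We conclude that
$$P\big(\phi(2\beta)-\phi(\kappa\beta)>C\beta^{-1/10}\big)\le C\exp(-\beta^{9/10}),\qquad1\le\beta\le m^{5/4}.\tag{3.7}$$

Let $1\le\beta_0\le m$ and $\beta_j=(2/\kappa)^j\beta_0$, so that $\kappa\beta_{j+1}=2\beta_j$. Sum (3.7) over all $\beta_j\le m^{5/4}$. The increments telescope, and (3.1) gives
$$P\big(\lambda_{\max}(X)>\phi(\kappa\beta_0)+C\beta_0^{-1/10}+Cm^{-1/4}\big)\le C\exp(-\beta_0^{9/10}).\tag{3.8}$$

We complete Case I first. Only words in which every generator occurs an even number of times have nonzero trace. Hence the odd moments of $S_1$ vanish and
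$$0\le\tau S_1^{2j}\le(2j-1)!!.\tag{3.9}$$
So (1.2) may be summed over the exponential series. For each fixed $b$, $\phi(b)$ then converges in probability to a number not exceeding $\lambda$. Letting $m\to\infty$ and then $\beta_0\to\infty$ in (3.8), we obtain
$$P(\lambda_{\max}(X)>\lambda+\eta)\to0\qquad\text{for every }\eta>0.\tag{3.10}$$

In Case II, the result just proved shows that $X=f(S)$ with probability tending to one. Also $\|X\|\le C$. Thus (1.2) and (3.8) give (3.10) in this case too.

Finally, we improve the probability in both cases. The function
$$\psi(t)=\log\tau\exp\{\beta(A_i+D_i+t(B_i+R_i))\}$$
is even, as one sees by applying $\sigma_i$. It satisfies $0\le\psi''\le\beta^2\|B_i+R_i\|^2$. Consequently, for $\beta\ge1$,
$$|\log\tau e^{\beta X}-\log\tau e^{\beta A_i}|\le C\beta^2/m .$$
The quantity $\tau e^{\beta A_i}$ does not depend on $(\epsilon_{ij})_j$. So changing these signs changes $\phi(\beta)$ by at most $C\beta/m$.

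Order $J$, and apply the bounded differences inequality to the $dm$ independent blocks $(\epsilon_{ij})_{j<i}$. This gives
$$P(|\phi(\beta)-E\phi(\beta)|\ge\eta)\le2\exp(-c\eta^2m/\beta^2).$$
Take $\beta=m^{1/4}$. By (3.1) and (3.10), we must have $E\phi(\beta)\le\lambda+2\eta$ for large $m$. Now (3.8) with $\kappa\beta_0=m^{1/4}$ yields, for large $m$,
$$P(\lambda_{\max}(X)>\lambda+4\eta)\le C\exp(-cm^{9/40}).$$
Case I, applied to each $S_a$, bounds $P(X\ne f(S))$ in Case II by an expression of the same form. Since $9/40>1/5$ and $\eta$ is arbitrary, Theorem 2 follows.

## 4. Proof of Theorem 3

Let $\mathrm{tr}$ be the normalized trace on matrices of order $2^n$. We use two elementary facts about a uniform Pauli string $W$:

1. $E\,WUW=(\mathrm{tr}\,U)I$ for every matrix $U$.
2. The product of $W$ with a fixed Pauli string has nonzero trace with probability $4^{-n}$.

We first check that, for each fixed $p$,
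$$\mathrm{tr}\,H^p\to\frac1{2\pi}\int_{-2}^2x^p\sqrt{4-x^2}\,dx\qquad\text{in }L^2.\tag{4.1}$$
Expand the first two moments of $\mathrm{tr}\,H^p$. After averaging over the signs, the index patterns other than pairings contribute $O(1/m)$. By fact 2, a pairing that links two different traces contributes $O(4^{-n})$. The remaining pairings factor over the traces.

A noncrossing pairing contributes $1+o(1)$. For a crossing pairing, average first over a string whose pair crosses some others. The result vanishes unless the product of those other strings is a multiple of $I$, so the contribution is $O(4^{-n})$. This proves (4.1).

It follows that $\lambda_{\max}(H)\ge2-o(1)$ in probability. Since $H$ and $-H$ have the same law, only the upper bound for $\lambda_{\max}(H)$ remains. By passing to subsequences, we may treat $m>n^5$ and $m\le n^5$ separately.

For $m>n^5$ we quote the universality theorem of [6]. Let $H$ be a sum of independent centered Hermitian matrices of order $N$, each of norm at most $R$. Put
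$$\sigma^2=\|EH^2\|,\qquad\sigma_*^2=\sup_{\|u\|=\|v\|=1}E|\langle u,Hv\rangle|^2.$$
With probability at least $1-Ne^{-t}$, the spectrum of $H$ is within Hausdorff distance
$$C(\sigma_*t^{1/2}+R^{1/3}\sigma^{2/3}t^{2/3}+Rt)$$
of that of the Gaussian matrix with the same covariance. In our case that matrix is the normalized Gaussian unitary ensemble, with $\sigma=1$, $\sigma_*^2=2^{-n}$ and $R=m^{-1/2}$. Taking $t=n$ gives the assertion.

Now let $m\le n^5$. Define $\epsilon_{ij}$ by $W_iW_j=\epsilon_{ij}W_jW_i$. Form $\mathcal A$, $X=S_1$, $\phi$ and $\Theta$ as in Case I, with $d=1$ and $\kappa=3/2$. These signs need not be independent, but Lemma 3 still applies.

Write $H_\xi$ for $H$ with a given sign vector $\xi$. The map $\pi_\xi:P_i\mapsto\xi_iW_i$ is a representation of $\mathcal A$, and
$$\pi_\xi X=H_\xi,\qquad\tau=E_\xi\,\mathrm{tr}\circ\pi_\xi .$$
By (4.1) and (3.9), for each fixed $b$, $\phi(b)$ converges in probability to a number not exceeding $2$.

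Set $k=\lfloor n/(6\log_2n)\rfloor$. With probability at least $1-(m+1)^k4^{-n}\ge1-2^{-n}$, no nonempty product of at most $k$ of the $W_i$ is a multiple of $I$. On this event,
$$\mathrm{tr}\,H_\xi^p=\tau X^p\qquad\text{for every }\xi\text{ and every }p\le k.\tag{4.2}$$

Fix a large constant $\beta_0$, and let $\beta_0\le\beta\le\min\{m,n\}^{21/20}$. By fact 1,
$$E_{W_i}\|e^{\beta A_i/2}B_ie^{\beta A_i/2}\|_2^2=m^{-1}E_\xi\big(\mathrm{tr}\,e^{\beta\pi_\xi A_i}\big)^2 .$$
As before, Markov's and Weyl's inequalities show that, with probability at least $1-e^{-\beta\delta}$,
$$\Theta(\beta)\le e^{2\beta\delta}\,e^{-2\beta\phi(2\beta)}\,E_\xi\big(\mathrm{tr}\,e^{\beta H_\xi}\big)^2 .\tag{4.3}$$

We claim that (4.2), (4.3) and $\phi(\kappa\beta)\le3$ together imply
$$\phi(2\beta)\le\phi(\kappa\beta)+C\beta^{-1/10}+C\beta^{9/10}/k .\tag{4.4}$$

To see this, put
$$b=\min\{\kappa\beta,k/5\},\qquad t=\phi(b)+20\beta\delta/b .$$
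We have $0\le\phi(b)\le\phi(\kappa\beta)\le3$. For large $\beta_0$ and $n$ it follows that $t\le4$ and $bt\ge1$.

Let $p$ be the even integer with $bt\le p<bt+2$. Then $p\le k$, and
$$(x/t)^p\le\Big(\frac{p}{e\,bt}\Big)^pe^{b|x|}\le e^6e^{b|x|-bt}\qquad\text{for all real }x.$$
The spectrum of $X$ is symmetric. So (4.2) shows that, for every $\xi$, the proportion of eigenvalues of $H_\xi$ above $t$ is at most
$$t^{-p}\,\tau X^p\le2e^6e^{-b(t-\phi(b))}=2e^6e^{-20\beta\delta}.$$
Splitting the trace at $t$ and using the Cauchy–Schwarz inequality, we get
$$E_\xi\big(\mathrm{tr}\,e^{\beta H_\xi}\big)^2\le2e^{2\beta t}+4e^6e^{-20\beta\delta}e^{2\beta\phi(2\beta)} .$$
If $\phi(2\beta)<t+10\delta$, then (4.4) holds directly. Otherwise (4.3) gives $\Theta(\beta)\le Ce^{-18\beta\delta}\le e^{-9\beta\delta}$, and (4.4) follows from Lemma 3.

Apply (4.4) successively to $\beta_j=(2/\kappa)^j\beta_0$, stopping at the last term $\beta_*\le\min\{m,n\}^{21/20}$. The increments add up to at most
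$$C\beta_0^{-1/10}+Cn^{189/200}/k=C\beta_0^{-1/10}+o(1).$$
For large $\beta_0$, the condition $\phi(\kappa\beta_j)\le3$ is therefore preserved at every step. Thus
$$\phi(2\beta_*)\le2+C\beta_0^{-1/10}+o(1)$$
with probability at least $1-C\exp(-\beta_0^{9/10})-o(1)$.

If $m\le n$, then by (3.1),
$$\lambda_{\max}(H)\le\lambda_{\max}(X)\le\phi(2\beta_*)+m/\beta_* .$$
If $m>n$, Markov's inequality in $\xi$ gives $\mathrm{tr}\,e^{2\beta_*H}\le2^n\,\tau e^{2\beta_*X}$ with probability at least $1-2^{-n}$. In that event,
$$\lambda_{\max}(H)\le\phi(2\beta_*)+n/\beta_* .$$
In both cases the last term tends to zero. Letting $\beta_0\to\infty$ completes the proof.

## 5. Proof of Theorem 4

By (4.1), the empirical spectral distribution function of $H$ converges in probability to that of the semicircle law. The convergence is uniform, since the limit is continuous. By Theorem 3, the point $(1-\eta)\lambda_{\min}(H)$ tends to $-(2-2\eta)$ in probability. Evaluating the distribution function at this point gives the result.
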